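\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\tr}{\tilde\rho}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1.}}
\numberwithin{equation}{section}

\title{Existence of rogue waves for the two-layer Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

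\begin{abstract}
We construct rogue waves for the Euler equations of two ideal fluids in a channel. These solutions exist for all times, have a real analytic interface, and return to one and the same shear flow as $|t|+|x|\to\infty$. To our knowledge, they are the first exact rogue waves of a free boundary Euler system. They appear when the shear slightly exceeds the value at which the longest waves become Kelvin--Helmholtz unstable. On the whole $(t,x)$-plane, they are described by the rational solution of the Boussinesq equation
\[
\partial_t^2Q+\partial_x^2\big(Q-\partial_x^2Q-3Q^2\big)=0 .
\]
We also prove that the threshold is sharp: there are no small rogue waves at or below it. The results cover irrotational layers of any depths and any stable density ratio. Constant vorticity is allowed in each layer, which also gives rogue waves for the homogeneous Euler equations with a vortex sheet.

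The proof uses the Kelvin--Helmholtz instability as a source of ellipticity in space and time. The Dirichlet--Neumann operators of the two layers combine into a symbol whose inverse recovers exactly the derivative lost in the nonlinearity, uniformly in the long wave limit.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rogue waves}
A rogue wave is a disturbance that ``appears from nowhere and disappears without a trace'' \cite{AAT}. In mathematical terms, it is a nontrivial solution of an evolution equation that converges to a background state as $|t|+|x|\to\infty$. The best known example is Peregrine's solution of the cubic Schr\"odinger equation \cite{Peregrine}, whose profile has been observed in a wave tank \cite{CHA}. For long waves, the corresponding example is the solution
\begin{equation}\label{Q}
Q(t,x)=2\partial_x^2\log(3+t^2+x^2)=4\,\frac{3+t^2-x^2}{(3+t^2+x^2)^2}
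\end{equation}
of the Boussinesq equation
\begin{equation}\label{Bq}
\partial_t^2Q+\partial_x^2\big(Q-\partial_x^2Q-3Q^2\big)=0 .
\end{equation}
It was found as the lump of the KP-I equation \cite{MZBIM}, and was studied as a rogue wave by Clarkson and Dowie \cite{CD}. Equations of Boussinesq type have long been known to govern, formally, long waves on marginally stable shear flows \cite{Hickernell,HP}.

These examples come from complete integrability, and much less is known without it. Plum and Reichel \cite{PR} found rogue waves for a semilinear curl-curl wave equation. Recently, Henninger \cite{Henninger} obtained them by variational methods for semilinear wave equations whose coefficients depend on $t$ and $x$ so as to open a spectral gap.

\subsubsection{The existence problem for the Euler equations}
The integrable models are approximations of the Euler equations, and one would like to know whether the Euler equations themselves have rogue waves. The rigorous results we know of concern bounded time intervals. Su \cite{Su} gave a partial justification of Peregrine's solution from the deep water wave equations on the modulation time scale. Berti, Grande, Maspero and Staffilani \cite{BGMS} computed the probability that a large crest forms from random data on long, finite time scales. Neither result controls a solution as $t\to\pm\infty$. In a nonintegrable system, one generally expects the wave to leave some radiation behind.

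We study the question for the interface between two fluids. Without surface tension, the Cauchy problem is ill-posed in Sobolev spaces, because the equations are elliptic in space and time when the velocity jumps \cite{KL,Wu}. We refer to \cite{LannesTwo} for the stabilizing role of gravity and capillarity. Duchon and Robert \cite{DR} used this ellipticity to construct analytic vortex sheets that exist for $t>0$ and flatten as $t\to+\infty$. Their solutions form a stable manifold. A rogue wave must lie on both the stable and the unstable manifold, and it cannot be found by perturbing a solution of the linearized equations.

\emph{The purpose of this paper is to prove that the two-layer Euler equations have exact rogue waves, and to determine the shear flows from which they bifurcate.}

\subsection{The governing equations}
Fluid $1$ occupies $\{-h_1<z<\eta(t,x)\}$ and fluid $2$ occupies $\{\eta(t,x)<z<h_2\}$, where $x\in\R$. Their densities are $\rho_1,\rho_2>0$. The velocities $\mathbf u_j=(u_j,w_j)$ and the pressures $P_j$ satisfy
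\begin{equation}\label{Euler}
\begin{cases}
\rho_j(\partial_t\mathbf u_j+\mathbf u_j\cdot\nabla\mathbf u_j)+\nabla P_j=-\rho_jg\,\mathbf e_z,\quad \nabla\cdot\mathbf u_j=0 &\text{in fluid }j,\\
\partial_t\eta+u_j\partial_x\eta=w_j,\quad P_1=P_2&\text{on }z=\eta,\\
w_j=0&\text{on the walls.}
\end{cases}
\end{equation}
The background is the shear flow $\eta=0$, $\mathbf u_j=(U_j+\sigma_jz,0)$. We collect its parameters in $\mathbf p=(\rho_j,h_j,U_j,\sigma_j,g)$. To treat the two layers together, we set
\[
\tr_1=\rho_1,\quad \tr_2=-\rho_2,\qquad d_1=h_1,\quad d_2=-h_2,\qquad \kappa=\tfrac12\sum_j\tr_j\sigma_j .
\]

We consider flows with the same vorticity as the background in each layer:
\[
u_j=U_j+\sigma_jz+\partial_z\psi_j,\qquad w_j=-\partial_x\psi_j .
\]
Given $\V=(\eta,q)$, the stream function $\psi_j$ is the finite energy solution of
\begin{equation}\label{psi}
\Delta\psi_j=0\ \text{ in fluid }j,\qquad \psi_j|_{z=-d_j}=0,\qquad \psi_j|_{z=\eta}=f_j:=q-U_j\eta-\tfrac12\sigma_j\eta^2 .
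\end{equation}
Thus $q$ is the perturbation of the flux in the lower layer. Using the traces of $u_j$ and $w_j$ on the interface, we define
\begin{equation}\label{KB}
\begin{aligned}
K_j&=u_j+w_j\partial_x\eta, & \K(\V)&=\sum_j\tr_j(K_j-U_j)-\kappa\eta,\\
B_j&=\tfrac12(u_j^2-w_j^2)+u_jw_j\partial_x\eta+g\eta,\qquad & \B(\V)&=\sum_j\tr_j\big(B_j-\tfrac12U_j^2\big)-\kappa q .
\end{aligned}
\end{equation}
For such flows, \eqref{Euler} is equivalent to
\begin{equation}\label{main}
\begin{cases}
\partial_t\eta+\partial_xq=0,\\
\partial_t\K(\V)+\partial_x\B(\V)=0 .
\end{cases}
\end{equation}

Indeed, differentiating the last condition in \eqref{psi} gives $\partial_xq=u_j\partial_x\eta-w_j$. Hence the first equation of \eqref{main} is the kinematic condition for both fluids. The vorticity is constant in each layer, so the acceleration is a gradient. This defines $P_j$ up to a function of $t$. By the kinematic condition, the traces satisfy
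\[
\partial_tK_j+\partial_xB_j=(\partial_t+u_j\partial_x)u_j+\partial_x\eta\,\big((\partial_t+u_j\partial_x)w_j+g\big)=-\rho_j^{-1}\partial_x\big(P_j|_{z=\eta}\big).
\]
The terms with $\kappa$ cancel in \eqref{main}, so the second equation says that $(P_1-P_2)|_{z=\eta}$ is independent of $x$. We make it vanish by adjusting the function of $t$.

\subsubsection{The long wave threshold}
A linear wave $e^{i\xi(x-ct)}$ satisfies $\mathcal D(c,\xi)=0$, where
\[
\mathcal D(c,\xi)=\sum_j\Big(\rho_j\xi\coth(h_j\xi)(c-U_j)^2+\tr_j\sigma_j(c-U_j)\Big)-g(\rho_1-\rho_2).
\]
Completing the square gives $\mathcal D(c,0)=a(c-c_0)^2+\delta$, with
\[
a=\frac{\rho_1}{h_1}+\frac{\rho_2}{h_2},\qquad c_0=\frac1a\Big(\sum_j\frac{\rho_jU_j}{h_j}-\kappa\Big),
\]
and
\begin{equation}\label{delta}
\delta=\gamma^2\sum_j\frac{h_j}{\rho_j}-\frac14\sum_j\rho_jh_j\sigma_j^2-g(\rho_1-\rho_2),\qquad
\gamma=\frac{U_1-U_2-\frac12(h_1\sigma_1+h_2\sigma_2)}{h_1/\rho_1+h_2/\rho_2}.
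\end{equation}
Long waves are neutrally stable when $\delta<0$, while all wavelengths are unstable when $\delta>0$. The coefficients of dispersion and nonlinearity will be
\begin{equation}\label{beta}
b=\frac13\sum_j\rho_jh_j(U_j-c_0)^2,\qquad
\beta=\frac32\gamma^2\Big(\frac1{\rho_1}-\frac1{\rho_2}\Big)+\frac18\big(\rho_1\sigma_1^2-\rho_2\sigma_2^2\big).
\end{equation}

\subsection{Main results}
We need two definitions.

\begin{Def}[Rogue wave]
A rogue wave on the flow $\mathbf p$ is a real solution $\V=(\eta,q)\neq0$ of \eqref{main} on $\R_t\times\R_x$ such that $-h_1<\eta<h_2$ and $\V\in H^s(\R^2)$ for every $s$.
\end{Def}

\begin{Def}[Sheared family]
A sheared family is a compact set $\mathscr P$ of parameters on which $\rho_j>0$, $h_j>0$ and $U_1\neq U_2$.
\end{Def}

On a sheared family, $a$ and $b$ are bounded above and bounded away from zero.

\begin{thm}\label{Thm1}
Let $\mathscr P$ be a sheared family on which $\beta\ne0$. There are $\ve_0,C>0$ such that every $\mathbf p\in\mathscr P$ with $\delta=\ve^2$, $0<\ve\le\ve_0$, carries a rogue wave. The function $\eta$ is real analytic on $\R^2$, and the velocity is smooth up to the boundary of each fluid. With
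\[
\mathsf t=\frac{\ve^2t}{\sqrt{ab}},\qquad \mathsf x=\frac{\ve(x-c_0t)}{\sqrt b},
\]
we have, for all $(t,x)\in\R^2$,
\begin{align}
\Big|\eta(t,x)-\frac{3\ve^2}{\beta}Q(\mathsf t,\mathsf x)\Big|&\le\frac{C\ve^3}{1+\mathsf t^2+\mathsf x^2},\label{est eta}\\
\sup_z\big|\mathbf u_j(t,x,z)-(U_j+\sigma_jz,0)\big|&\le\frac{C\ve^2}{1+\mathsf t^2+\mathsf x^2}.\label{est u}
\end{align}
Moreover, $|\V|_{H^3(\R^2)}\le C\ve^{1/2}$.
\end{thm}

\begin{remark}
The decay rate is attained. Since $Q(\mathsf t,0)=4/(3+\mathsf t^2)$, estimate \eqref{est eta} shows that $|\eta(t,c_0t)|$ is comparable to $\ve^2/(1+\ve^4t^2)$ for all $t\in\R$.
\end{remark}

The next result shows that small rogue waves exist only when $\delta$ is small and positive.

\begin{thm}\label{Thm2}
Let $\mathscr P$ be a sheared family. There are $c_1,n_0>0$ such that the following holds for every rogue wave on a flow $\mathbf p\in\mathscr P$.
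\begin{itemize}
\item[1.] We have $\sup_{\R^2}(|\eta|+|\partial_x\eta|)\ge c_1|\delta|$.
\item[2.] If $|\V|_{H^3(\R^2)}\le n_0$, then $\delta>0$.
\end{itemize}
\end{thm}

In particular, the waves of Theorem \ref{Thm1} have the smallest possible size, up to a constant factor. We single out two cases.

\begin{cor}\label{Cor}
Let $h_1,h_2>0$ be arbitrary.
\begin{itemize}
\item[1.] (Irrotational layers.) Let $\rho_1>\rho_2>0$, $g>0$, $\sigma_1=\sigma_2=0$, and
\[
U_c=\Big(g(\rho_1-\rho_2)\Big(\frac{h_1}{\rho_1}+\frac{h_2}{\rho_2}\Big)\Big)^{1/2}.
\]
There is $n_0>0$ such that, for $|U_1-U_2|$ close enough to $U_c$, a rogue wave with $|\V|_{H^3}\le n_0$ exists if and only if $|U_1-U_2|>U_c$.
\item[2.] (Homogeneous fluid.) Let $\rho_1=\rho_2$, $g=0$ and $|\sigma_1|\ne|\sigma_2|$. Then rogue waves exist for all jumps $U_1-U_2$ in a nonempty open set.
\end{itemize}
\end{cor}

\begin{remark}
In the first case $\beta<0$, so the wave is a trough flanked by two lower crests. Some shear is necessary: if $U_1=U_2$, there is no rogue wave of any size (see Remark \ref{no shear}). In the second case the normal velocity and the pressure are continuous across the sheet. We therefore obtain a weak solution of the ordinary incompressible Euler equations in a strip that is homoclinic to a shear flow.
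\end{remark}

\begin{remark}
As for \eqref{Q}, the background is flat and linearly unstable. We make no claim about the stability of these solutions. We also do not address the existence of an exact Peregrine wave on a Stokes wave of a single fluid. The degenerate case $\beta=0$ is not covered by Theorem \ref{Thm1}.
\end{remark}

\subsubsection{Strategy and outline of the proofs}
We solve \eqref{main} on the whole plane at once. Let $(\tau,\xi)$ be dual to $(t,x)$. The Dirichlet--Neumann operator of fluid $j$ enters the linearized problem through a symbol of size $|\xi|(\tau+U_j\xi)^2$ at high frequency. Each of these symbols vanishes on a line, but their sum is comparable to $|\xi|(\tau^2+\xi^2)$ when $U_1\ne U_2$. If also $\delta>0$, the full symbol vanishes only at the origin. There is then no real frequency at which the wave could radiate.

In Section \ref{Sec KB}, we show that the nonlinear parts of $\K$ and $\B$ lose one $x$-derivative and improve the decay in $(t,x)$. In Section \ref{Sec symbol}, we show that the inverse of the linear part recovers this derivative and converges in operator norm in the long wave limit. Theorem \ref{Thm1} follows in Section \ref{Sec Thm1}, where we use the nondegeneracy of $Q$ proved by Liu and Wei \cite{LW}.

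This type of fixed point argument goes back at least to Friesecke and Pego \cite{FP}. The closest constructions are those of steady gravity-capillary waves from KP-I lumps, by Gui, Lai, Liu, Wei and Yang \cite{GLLWY} and by Groves and Wahl\'en \cite{GW}; see also \cite{EG}. In those works the second variable is a space variable, and the symbol is positive because of strong surface tension.

In Section \ref{Sec identities}, we derive three exact identities for rogue waves. They are analogues for the Euler equations of the Pohozaev identities of de Bouard and Saut \cite{dBS} for the KP equations. We use them in Section \ref{Sec Thm2} to prove Theorem \ref{Thm2}.

\subsection{Definitions and notation}\label{Sec notation}
\begin{itemize}
\item We write $A\lesssim B$ if $A\le CB$, with $C$ independent of $\ve\in(0,1]$ and of $\mathbf p\in\mathscr P$. We write $A\sim B$ if $A\lesssim B\lesssim A$. We set $\jb{\cdot}=(1+|\cdot|^2)^{1/2}$.
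\item The Fourier transform is unitary, $\D=-i\partial$, and $|\cdot|_2$ is the norm of $L^2(\R^2)$.
\item System \eqref{main} is invariant under $x\mapsto x-c_0t$, $U_j\mapsto U_j-c_0$, $q\mapsto q-c_0\eta$. \emph{In all proofs we assume that $c_0=0$.} Then $\rho_j(U_j/d_j-\sigma_j/2)=\gamma$ for $j=1,2$, and
\begin{equation}\label{frame}
\begin{gathered}
\kappa=\sum_j\frac{\tr_jU_j}{d_j},\qquad \delta=\sum_j\tr_j\Big(\frac{U_j^2}{d_j}-\sigma_jU_j-g\Big),\\
\beta=\frac12\sum_j\tr_j\Big(\sigma_j^2-\frac{3\sigma_jU_j}{d_j}+\frac{3U_j^2}{d_j^2}\Big).
\end{gathered}
\end{equation}
\item The dispersive part of the flat Dirichlet--Neumann symbol is
\[
\mu_j(k)=\rho_j\big(k\coth(h_jk)-h_j^{-1}\big)=k^2\tilde\mu_j(k).
\]
The function $\tilde\mu_j$ is smooth and even, $\tilde\mu_j\sim\jb k^{-1}$, and its derivatives are $O(\jb k^{-1})$. Also $\tilde\mu_j(0)=\rho_jh_j/3$, so that $b=\sum_j\tilde\mu_j(0)U_j^2$.
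\item Since $U_1\neq U_2$, we have
\begin{equation}\label{shear}
|z_1-U_1z_2|^2+|z_1-U_2z_2|^2\sim|z_1|^2+|z_2|^2\qquad\text{for }z_1,z_2\in\mathbb C.
\end{equation}
\item The long wave variables are $Y=(T,X)=(\ve^2t,\ve x)$. We set $\J=\jb{\ve\D_X}$.
\item Let $\theta\in[2,4]$ and $r\ge0$. For a function $v(Y)$ with values in a Hilbert space $\mathsf H$, let
\[
\|v\|_{\theta,r}=\sum_{\alpha\in\N^2}\frac{r^{|\alpha|}}{\alpha!}\,\sup_{Y\in\R^2}\jb Y^\theta\,\|\partial^\alpha v\|_{H^2(B(Y,1);\mathsf H)} .
\]
The associated Banach space is $\Y^r_\theta(\mathsf H)$. We omit $\mathsf H$ when it is $\mathbb C$ or $\mathbb C^2$. If $r>0$, its elements are real analytic and all their derivatives are $O(\jb Y^{-\theta})$. Further properties are given in Appendix \ref{Tools}.
\item For $\zeta=(\tau,\xi)\ne0$ we set $\vartheta=\min\{1,|\zeta|\}$. For a symbol $M(\zeta)$ we set
\[
[M]=\max_{|\alpha|\le6}\ \sup_{\zeta\ne0}\ \vartheta^{|\alpha|}|\partial^\alpha M(\zeta)| .
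\]
\item We fix an even function $\chi\in C_c^\infty(\{|\zeta|<2\})$ that equals $1$ for $|\zeta|\le1$, and we set $\chi_R=\chi(\cdot/R)$.
\end{itemize}

\section{Properties of $\K$ and $\B$}\label{Sec KB}

We first compute the linear and quadratic terms. Let $\Lambda_j=\D_x\coth(d_j\D_x)$ and $f_j^1=q-U_j\eta$. We expand \eqref{psi} about $z=0$ in the usual way \cite{CS}. The terms of order one and two in $\psi_j$ are harmonic in the flat strip, with traces $f_j^1$ and $-\eta\Lambda_jf_j^1-\frac12\sigma_j\eta^2$. Hence, on the interface,
\begin{equation}\label{Taylor}
\begin{aligned}
u_j&=U_j+(\sigma_j\eta+\Lambda_jf^1_j)-\Lambda_j\big(\eta\Lambda_jf_j^1+\tfrac12\sigma_j\eta^2\big)-\eta\,\partial_x^2f_j^1+\text{cubic terms},\\
w_j&=-\partial_xf_j^1+\text{quadratic terms}.
\end{aligned}
\end{equation}
By \eqref{frame}, we can therefore write
\begin{equation}\label{linear}
\begin{aligned}
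\B(\V)&=-\delta\eta+\sum_jU_j\mu_j(\D_x)(q-U_j\eta)+N_\B(\V),\\
\K(\V)&=aq+\sum_j\mu_j(\D_x)(q-U_j\eta)+N_\K(\V),
\end{aligned}
\end{equation}
where $N=(N_\B,N_\K)$ contains the terms of order at least two.

In the rest of this section, $\V$ is regarded as a function of $Y$, so that $\partial_x=\ve\partial_X$.

\begin{prop}\label{Prop N}
Let $r>0$ and $\ve\in(0,1]$.
\begin{itemize}
\item[1.] The map $v\mapsto\J^{1/2}N(\J^{-3/2}v)$ extends to a bounded holomorphic map from a ball about $0$ in $\Y^r_2$ into $\Y_3^r$. It vanishes to second order at $0$. The radius and the bound are uniform in $\ve$ and $\mathbf p$.
\item[2.] For real $v$ in this ball and $\V=\J^{-3/2}v$, the functions $\psi_j$ are smooth up to the boundary, and $|\nabla_{x,z}\psi_j|\lesssim\jb Y^{-2}\|v\|_{2,r}$.
\item[3.] If $\V\in H^{7/2}(\R_x)$ is small in $H^{5/2}(\R_x)$, then
\begin{equation}\label{dxN}
|\partial_xN(\V)|_{H^{3/2}(\R)}\lesssim|\V|_{H^{5/2}(\R)}|\partial_x\V|_{H^{5/2}(\R)} .
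\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
We treat one layer at a time and omit the index $j$.

\step{1} \emph{Spaces on the flat strip.} For $l=0,1,2$, let $\Z^l_\theta$ be the space of functions $\phi(Y,y)$, $0<y<1$, such that
\[
(\ve\partial_X)^{l_1}\partial_y^{l_2}\phi\in\Y^r_\theta(L^2(0,1))\qquad\text{for }l_1+l_2\le l .
\]
We have $\Z^1_\theta\subset\Y_\theta^r(H^1(0,1))$, and multiplication is bounded from $H^1(0,1)\times L^2(0,1)$ to $L^2(0,1)$. Lemma \ref{Lemma A1} and the Leibniz rule then give the continuous inclusions
\begin{equation}\label{products}
\Z_2^1\cdot\Z_2^0\subset\Z_3^0,\qquad \Z_2^1\cdot\Z_2^1\subset\Z_3^1,\qquad \Z^2_2\cdot\Z^2_2\subset\Z^2_3,
\end{equation}
with constants independent of $\ve$.

\step{2} \emph{Three linear operators.} Let
\[
\mathsf E(k,y)=\frac{\sinh(dky)}{\sinh(dk)},\qquad \mathsf G(k)=(\partial_y^2-d^2k^2)^{-1},
\]
where the inverse is taken with Dirichlet conditions on $(0,1)$. Both are holomorphic in a thin strip about the real $k$-axis. In that strip, for $0\le l\le2$,
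\[
\|\partial_y^l\mathsf E(k,\cdot)\|_{L^2(0,1)}\lesssim\jb k^{l-\frac12},\qquad \|\partial_y^l\mathsf G(k)\|_{L^2\to L^2}\lesssim\jb k^{l-2}.
\]
By Cauchy's estimates, their $k$-derivatives obey the same bounds on the real axis. We substitute $k=\ve\D_X$ and apply the first point of Lemma \ref{Lemma A2}. This shows that the operators
\begin{equation}\label{three}
\mathsf E\,\J^{-3/2}:\Y^r_\theta\to\Z^2_\theta,\qquad \mathsf G:\Z^0_\theta\to\Z^2_\theta,\qquad \phi\mapsto\J^{1/2}\phi|_{y=1}:\Z^1_\theta\to\Y^r_\theta
\end{equation}
are bounded uniformly in $\ve$. For the trace operator we have used the formula
\[
\phi|_{y=1}=\int_0^1\Big(\mathsf E\,\partial_y\phi+\frac{\partial_y\mathsf E}{1+ik}\,(1+\ve\partial_X)\phi\Big)\,\mathrm dy .
\]

\step{3} \emph{The elliptic problem.} We use a regularizing change of variables, as in \cite{LannesBook}. Let $\eta^\sharp=\mathsf E\eta\in\Z^2_2$ and $z=d(y-1)+\eta^\sharp$. For small real $v$, this maps the strip diffeomorphically onto the fluid layer, because $\partial_y\eta^\sharp$ is small in $\Z^1_2\subset L^\infty$. The physical derivatives become
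\[
\mathfrak d_z=(d+\partial_y\eta^\sharp)^{-1}\partial_y,\qquad \mathfrak d_x=\partial_x-(\partial_x\eta^\sharp)\,\mathfrak d_z .
\]
By \eqref{products} and a geometric series, they differ from $d^{-1}\partial_y$ and $\partial_x$ by multiples of $\partial_y$. The coefficients lie in $\Z_2^1$, are holomorphic in $v$, and vanish at $v=0$. Consequently,
\[
d^2(\mathfrak d_x^2+\mathfrak d_z^2)=\Delta_0+\mathsf R(v),\qquad \Delta_0=d^2\partial_x^2+\partial_y^2,
\]
where $\mathsf R(v):\Z^2_2\to\Z^0_3$ is holomorphic in $v$ and $\mathsf R(0)=0$. In the new variables, the solution of \eqref{psi} is
\[
\phi=\big(1+\mathsf G\mathsf R(v)\big)^{-1}\Big(\mathsf E(q-U\eta)-\frac\sigma2(1-\mathsf G\Delta_0)(\eta^\sharp)^2\Big).
\]
The Neumann series converges in $\Z^2_2$ for $v$ in a fixed ball. Moreover, $\phi-\mathsf E(q-U\eta)$ is holomorphic with values in $\Z^2_3$, and it vanishes to second order.

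\step{4} \emph{Conclusion.} On the interface, $u-U$, $w$, $\eta$ and $\partial_x\eta$ are the traces of
\[
\sigma\eta^\sharp+\mathfrak d_z\phi,\qquad -\mathfrak d_x\phi,\qquad \eta^\sharp,\qquad\partial_x\eta^\sharp .
\]
Each of these is the sum of a linear term in $\Z^1_2$ and a holomorphic remainder in $\Z^1_3$ that vanishes to second order. The quantities $K-U$ and $B-U^2/2$ are polynomials in them. Hence the first point follows from \eqref{products} and \eqref{three}.

The decay in the second point holds because $\mathfrak d_x\phi,\mathfrak d_z\phi\in\Z_2^1$. All $Y$-derivatives of $\phi$ take values in $H^2(0,1)$. The equation then gives the higher $y$-derivatives, so $\phi$ is smooth.

Finally, we have only used the product and multiplier properties of $\Y^r_\theta(\mathsf H)$, and these also hold for $H^1(\R_x;\mathsf H)$. With this space and $\ve=1$, the same proof shows that $N:H^{5/2}(\R)\to H^{3/2}(\R)$ is holomorphic near $0$ and vanishes to second order. Translation invariance gives $\partial_xN(\V)=\mathrm dN(\V)\partial_x\V$, which proves \eqref{dxN}.
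\end{proof}

We now scale the amplitudes. For $v=(v_1,v_2)$, let
\begin{equation}\label{scaling}
\eta=\ve^2\J^{-3/2}v_1,\qquad q=\ve^3\J^{-3/2}v_2,\qquad \mathcal N_\ve(v)=\ve^{-4}\J^{1/2}N(\eta,q).
\end{equation}

\begin{cor}\label{Cor N}
Fix $r>0$ and a ball about $0$ in $\Y_2^r$, of any radius. For small $\ve$, the map $\mathcal N_\ve$ and its first two derivatives are uniformly bounded on this ball, with values in $\Y_3^r$. Its first component satisfies
\begin{equation}\label{N quad}
\mathcal N_{\ve,1}(v)=\mathcal Q_\ve(v_1,v_1)+O(\ve)
\end{equation}
in the $C^1$ sense. Here $\mathcal Q_\ve:\Y_2^r\times\Y_2^r\to\Y_3^r$ is symmetric, bilinear and uniformly bounded. For $0\le r'<r$,
\begin{equation}\label{Q limit}
\|\mathcal Q_\ve(v_1,\tilde v_1)-\beta v_1\tilde v_1\|_{3,r'}\le C(r,r')\,\ve\,\|v_1\|_{2,r}\|\tilde v_1\|_{2,r}.
\end{equation}
\end{cor}

\begin{proof}
Let $\mathcal G$ be the map in the first point of Proposition \ref{Prop N}, and let $\mathcal G^2$ be its quadratic part. On every bounded complex ball,
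\[
\mathcal N_\ve(v)=\ve^{-4}\mathcal G(\ve^2v_1,\ve^3v_2)=\mathcal G^2(v_1,\ve v_2)+O(\ve^2)=\mathcal G^2(v_1,0)+O(\ve).
\]
Together with Cauchy's estimates, this gives every claim except \eqref{Q limit}.

By \eqref{Taylor}, $\mathcal Q_\ve(v_1,v_1)$ equals
\[
\J^{1/2}\sum_j\tr_j\Big(\tfrac12(\sigma_j\eta+\Lambda_jf_j^1)^2-U_j\Lambda_j\big(\eta\Lambda_jf_j^1+\tfrac12\sigma_j\eta^2\big)-U_j\partial_x(\eta\,\partial_xf_j^1)-\tfrac12(\partial_xf_j^1)^2\Big),
\]
evaluated at $\eta=\J^{-3/2}v_1$ and $f_j^1=-U_j\eta$. This expression is built from products and from multipliers $\mathsf m(\ve\D_X)$, where $\mathsf m$ is a smooth symbol of order at most one. For each of them, the symbol
\[
\ve^{-1}\jb\xi^{-2}\big(\mathsf m(\ve\xi)-\mathsf m(0)\big)
\]
and its derivatives are uniformly bounded. By Lemmas \ref{Lemma A1} and \ref{Lemma A2}, the operator $\mathsf m(\ve\D_X)-\mathsf m(0)$ therefore has norm $O(\ve)$ if we allow an arbitrarily small fixed loss in $r$. Replacing every multiplier by its value at $0$ leaves
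\[
\sum_j\tr_j\Big(\frac12\Big(\sigma_j-\frac{U_j}{d_j}\Big)^2+\frac{U_j^2}{d_j^2}-\frac{\sigma_jU_j}{2d_j}\Big)v_1^2=\beta v_1^2,
\]
by \eqref{frame}. Polarization gives \eqref{Q limit}.
\end{proof}

\section{Symbolic analysis of the linearized system}\label{Sec symbol}

We take the Fourier transform of \eqref{main} in $(t,x)$ and set $c=-\tau/\xi$. The system becomes $\hat q=c\hat\eta$ and $\hat\B=c\hat\K$ almost everywhere. By \eqref{linear}, this is equivalent to
\begin{equation}\label{Fourier}
\hat q=c\,\hat\eta,\qquad \mathcal D(c,\xi)\,\hat\eta=\widehat{N_\B}-c\,\widehat{N_\K},
\end{equation}
where
\begin{equation}\label{D}
\mathcal D(c,\xi)=\delta+ac^2+\sum_j\mu_j(\xi)(c-U_j)^2 .
\end{equation}

Now let $\delta=\ve^2$. In this section and the next, $\zeta=(\tau,\xi)$ is dual to $Y$. In the unknowns \eqref{scaling}, system \eqref{Fourier} reads
\begin{equation}\label{fixed}
v=M_\ve(\D)\,\mathcal N_\ve(v),\qquad
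M_\ve=\frac{\jb{\ve\xi}}{\mathsf P_\ve}\begin{pmatrix}\xi^2&\ve\tau\xi\\-\tau\xi&-\ve\tau^2\end{pmatrix},
\end{equation}
with
\[
\mathsf P_\ve=\xi^2+a\tau^2+\xi^2\sum_j\tilde\mu_j(\ve\xi)(\ve\tau+U_j\xi)^2 .
\]
These formulas also make sense for $\ve=0$. In that case $\mathsf P_0=\xi^2+a\tau^2+b\xi^4$, and the second column of $M_0$ vanishes. The factor $\jb{\ve\xi}$ accounts for the derivative lost in the nonlinearity.

\begin{prop}\label{Prop M}
For $\ve\in[0,1]$ and $R\ge1$,
\begin{equation}\label{est M}
[M_\ve]\lesssim1,\qquad [M_\ve-M_0]\lesssim\ve,\qquad [(1-\chi_R)M_0]\lesssim R^{-1/2}.
\end{equation}
The same bounds hold for the norms of the associated operators from $\Y_3^r$ to $\Y_2^r$.
\end{prop}

\begin{proof}
The last statement follows from \eqref{est M} and Lemma \ref{Lemma A2}.

We write $f\prec W$ if $|\partial^\alpha f|\lesssim\vartheta^{-|\alpha|}W$ for all $|\alpha|\le6$. This relation is compatible with sums and products. If $f\prec W$ and $f\gtrsim W$, then $1/f\prec1/W$. Let $L=\jb\xi$ and $J=\jb{\ve\xi}$. Then
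\[
\ve L\le J\le L,\qquad \xi\prec\vartheta L\lesssim|\zeta|,\qquad \tau\prec|\zeta|,\qquad J\prec J,\qquad \tilde\mu_j(\ve\xi)\prec J^{-1}.
\]

\step{1} \emph{Ellipticity.} Set $W_\ve=J|\zeta|^2+\vartheta^2L^4/J$. By \eqref{shear},
\[
\mathsf P_\ve\sim\tau^2+\xi^2+\frac{\xi^2(\ve^2\tau^2+\xi^2)}{J}\sim J\tau^2+\frac{\xi^2L^2}{J}\sim W_\ve .
\]
The last two equivalences are checked separately for $|\xi|\le1$ and $|\xi|\ge1$. The product rule gives
\[
\mathsf P_\ve\prec|\zeta|^2+\frac{\vartheta^2L^2}{J}\big(\ve^2|\zeta|^2+\vartheta^2L^2\big)\lesssim W_\ve .
\]
Thus $1/\mathsf P_\ve\prec1/W_\ve$. Since $W_\ve\ge2\vartheta L^2|\zeta|$, we obtain
\begin{equation}\label{entries}
\frac{J\xi^2}{\mathsf P_\ve},\ \frac{J\tau\xi}{\mathsf P_\ve}\ \prec\ \frac{J\vartheta L|\zeta|}{W_\ve}\lesssim\frac JL,\qquad\quad \frac{J\tau^2}{\mathsf P_\ve}\prec1 .
\end{equation}
This proves the first bound in \eqref{est M}. It also shows that the second column of $M_\ve$ is $\prec\ve$.

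\step{2} \emph{Convergence of the first column.} In the region $\ve|\xi|\ge1$ we have $1/L\le J/L\lesssim\ve$. There, by \eqref{entries}, the first columns of $M_\ve$ and $M_0$ are both $\prec\ve$.

In the region $\ve|\xi|\le1$ we have $\ve L\lesssim1$ and $W_\ve\sim W_0$. Moreover, $J-1$ and $\tilde\mu_j(\ve\xi)-\tilde\mu_j(0)$ are both $\prec\ve L$. Hence
\begin{align*}
\mathsf P_\ve-\mathsf P_0&=\xi^2\sum_j\Big(\tilde\mu_j(\ve\xi)\,\ve\tau(\ve\tau+2U_j\xi)+\big(\tilde\mu_j(\ve\xi)-\tilde\mu_j(0)\big)U_j^2\xi^2\Big)\\
&\prec\vartheta^2L^2\big(\ve^2|\zeta|^2+\ve\vartheta L|\zeta|+\ve\vartheta^2L^3\big)\lesssim\ve LW_0 .
\end{align*}
It follows that $(J\mathsf P_0-\mathsf P_\ve)/\mathsf P_\ve\prec\ve L$. The first column of $M_\ve-M_0$ is this factor times the first column of $M_0$, which is $\prec1/L$. This proves the second bound.

\step{3} \emph{High frequencies.} For $|\zeta|\ge1$, Young's inequality gives $W_0\gtrsim|\zeta|^{3/2}L$. By \eqref{entries}, $M_0\prec|\zeta|^{-1/2}$ in this region. This proves the third bound.
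\end{proof}

\section{Proof of Theorem \ref{Thm1}}\label{Sec Thm1}

We use the following result, stated with $t$ in place of the transverse variable.

\begin{thm}[Liu and Wei, Theorem 1 in \cite{LW}]\label{Thm LW}
Let $\varphi$ be a smooth solution on $\R^2$ of
\[
\partial_t^2\varphi+\partial_x^2\big(\varphi-\partial_x^2\varphi-6Q\varphi\big)=0
\]
that tends to zero as $|t|+|x|\to\infty$. Then $\varphi$ is a linear combination of $\partial_tQ$ and $\partial_xQ$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Let $\Y_{\mathrm e}$ be the space of real pairs $v\in\Y_2^r$ with $v(-Y)=v(Y)$. The radius $r$ is chosen in Step 1. If $\V$ is even in this sense, then $\psi_j$ and $u_j$ are even, while $w_j$ and $\partial_x\eta$ are odd. Hence $\K$ and $\B$ are even. The symbol $M_\ve$ is real and even. Therefore
\[
F_\ve(v)=v-M_\ve(\D)\mathcal N_\ve(v)
\]
maps any fixed ball of $\Y_{\mathrm e}$ into $\Y_{\mathrm e}$ when $\ve$ is small. We look for a zero of $F_\ve$.

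\step{1} \emph{The approximate solution.} Let $\Theta=3+T^2/(ab)+X^2/b$ and
\[
v^0=\frac{6b}{\beta}\big(\partial_X^2\log\Theta,\ -\partial_T\partial_X\log\Theta\big),\qquad\text{so that}\quad v_1^0=\frac3\beta\,Q\Big(\frac T{\sqrt{ab}},\frac X{\sqrt b}\Big).
\]
These rational functions are holomorphic and $O(\jb Y^{-2})$ in a complex strip about $\R^2$. By Cauchy's estimates, we can fix $r>0$ such that $v^0$ is bounded in $\Y_2^{2r}$ and depends continuously on $(a,b,\beta)$. From \eqref{Bq},
\[
a\partial_T^2v_1^0+\partial_X^2\big(v_1^0-b\partial_X^2v_1^0-\beta(v_1^0)^2\big)=0,\qquad \partial_Tv_1^0+\partial_Xv_2^0=0 .
\]
Equivalently, $v^0=M_0(\D)\big(\beta(v^0_1)^2,0\big)$. We apply Proposition \ref{Prop M}, then \eqref{N quad}, and then \eqref{Q limit} with the radii $2r$ and $r$. This gives
\begin{equation}\label{residual}
\|F_\ve(v^0)\|_{2,r}\lesssim\ve .
\end{equation}

\step{2} \emph{The limiting operator.} For $\varphi\in\Y_{\mathrm e}$, let
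\[
\mathcal L\varphi=\varphi-M_0(\D)\big(2\beta v_1^0\varphi_1,0\big).
\]
The map $\varphi_1\mapsto v_1^0\varphi_1$ is bounded from $\Y_2^r$ to $\Y_4^r$. By Lemma \ref{Lemma A1}, it is compact as a map into $\Y_3^0$. The operator $\chi_R(\D)$ is bounded from $\Y_3^0$ to $\Y_3^r$, so
\[
\varphi\mapsto(\chi_RM_0)(\D)\big(2\beta v_1^0\varphi_1,0\big)
\]
is compact on $\Y_{\mathrm e}$. Letting $R\to\infty$ in the third bound of \eqref{est M}, we see that $1-\mathcal L$ is compact.

Suppose that $\mathcal L\varphi=0$. Then $\varphi_1$ is smooth, tends to zero at infinity, and solves
\[
a\partial_T^2\varphi_1+\partial_X^2\big(\varphi_1-b\partial_X^2\varphi_1-2\beta v_1^0\varphi_1\big)=0 .
\]
After a rescaling, Theorem \ref{Thm LW} shows that $\varphi_1$ is a combination of $\partial_Tv_1^0$ and $\partial_Xv_1^0$. These functions are odd, so $\varphi_1=0$, and then $\varphi=0$.

By the Fredholm alternative, $\mathcal L$ is invertible. It depends continuously on $(a,b,\beta)$ in operator norm, because the symbols $\partial_aM_0=-\tau^2M_0/\mathsf P_0$ and $\partial_bM_0=-\xi^4M_0/\mathsf P_0$ are bounded in $[\,\cdot\,]$. Since $\mathscr P$ is compact, $\|\mathcal L^{-1}\|\lesssim1$.

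\step{3} \emph{Convergence of the linearization.} By Proposition \ref{Prop M} and Corollary \ref{Cor N},
\[
\big(\mathcal L-\mathrm dF_\ve(v^0)\big)\varphi=2M_0(\D)(e_\ve,0)+O(\ve\|\varphi\|_{2,r}),\qquad e_\ve=\mathcal Q_\ve(v_1^0,\varphi_1)-\beta v_1^0\varphi_1 .
\]
Corollary \ref{Cor N} also gives
\[
\|e_\ve\|_{3,r}\lesssim\|\varphi\|_{2,r},\qquad \|e_\ve\|_{3,0}\lesssim\ve\|\varphi\|_{2,r}.
\]
We use the first bound for $(1-\chi_R)M_0$ and the second for $\chi_RM_0$. The result is
\[
\|\mathcal L-\mathrm dF_\ve(v^0)\|\le CR^{-1/2}+C(R)\,\ve .
\]
Since $R$ is arbitrary, $\|\mathcal L-\mathrm dF_\ve(v^0)\|\to0$ as $\ve\to0$, uniformly on $\mathscr P$.

\step{4} \emph{The fixed point.} The second derivative of $F_\ve$ is uniformly bounded near $v^0$. Hence there is $r_1>0$ such that, for small $\ve$, the map
\[
v\mapsto v-\mathcal L^{-1}F_\ve(v)
\]
has Lipschitz constant at most $\frac12$ on the ball $\|v-v^0\|_{2,r}\le r_1$ of $\Y_{\mathrm e}$. By \eqref{residual}, it maps this ball into itself. Its fixed point solves \eqref{fixed} and satisfies $\|v-v^0\|_{2,r}\lesssim\ve$.

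Define $\V$ by \eqref{scaling}. Then $\V$ is analytic and belongs to every $H^s(\R^2)$. It solves \eqref{Fourier}, and hence \eqref{main}. As in the proof of Corollary \ref{Cor N}, we have $\|(\J^{-3/2}-1)v^0\|_{2,r}\lesssim\ve$. Therefore
\[
\big\|(\ve^{-2}\eta,\ve^{-3}q)-v^0\big\|_{2,r}\lesssim\ve .
\]
This gives \eqref{est eta}. For small $\ve$ it also shows that $\V\ne0$ and $-h_1<\eta<h_2$. Estimate \eqref{est u} and the smoothness of the velocity follow from the second point of Proposition \ref{Prop N}. Finally, $\mathrm dt\,\mathrm dx=\ve^{-3}\mathrm dY$, so $|\V|_{H^3(\R^2)}\lesssim\ve^2\ve^{-3/2}=\ve^{1/2}$.
\end{proof}

\section{Integral identities}\label{Sec identities}

We return to the variables $(t,x)$. Throughout this section, $\V$ is a rogue wave. Since $\eta$ tends to zero at infinity, the interface stays at a positive distance from the walls. By elliptic regularity, $\psi_j$ and all its derivatives are then square integrable in $(t,x,z)$, and their traces are square integrable in $(t,x)$.

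We introduce the Lagrangian density
\begin{equation}\label{ell}
\begin{gathered}
\ell=\frac12\sum_j\tr_j\int_{-d_j}^\eta|\nabla\psi_j|^2\,\mathrm dz+\Pi(\eta,q),\\
\Pi(\eta,q)=\kappa\eta q-\sum_j\tr_j\Big(\frac{g+\sigma_jU_j}2\,\eta^2+\frac{\sigma_j^2}6\,\eta^3\Big),
\end{gathered}
\end{equation}
and the kinetic energy of the vertical motion
\[
e=\frac12\sum_j\tr_j\int_{-d_j}^\eta(\partial_x\psi_j)^2\,\mathrm dz,\qquad E=\int_{\R^2}e\,\mathrm dt\,\mathrm dx .
\]
The integrals in $z$ are oriented, so $e\ge0$. For $s=(s_1,s_2)$ near $(1,1)$, let $\Phi(s)$ be the integral over $\R^2$ of the density \eqref{ell} associated with $(s_1\eta,s_2q)$.

\begin{prop}\label{Prop id}
At $s=(1,1)$ we have
\begin{equation}\label{identities}
\Phi=-\partial_{s_1}\Phi=\partial_{s_2}\Phi=E .
\end{equation}
\end{prop}

\begin{proof}
We first compute the variation of $\ell$, and then apply it to translations.

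\step{1} \emph{The variation of $\ell$.} Let a dot denote any variation of $(\eta,q)$. Consider one layer and set $\bar U=U+\sigma\eta$. On the interface, \eqref{psi} gives $\dot\psi=\dot q-u\dot\eta$. We also have $\partial_z\psi-\partial_x\eta\,\partial_x\psi=K-\bar U$. Since $\psi$ is harmonic,
\[
\Big(\frac12\int_{-d}^\eta|\nabla\psi|^2\,\mathrm dz\Big)^{\textstyle\cdot}=\partial_x\int_{-d}^\eta\dot\psi\,\partial_x\psi\,\mathrm dz+(K-\bar U)(\dot q-u\dot\eta)+\frac12\big((u-\bar U)^2+w^2\big)\dot\eta .
\]
The coefficient of $\dot\eta$ in the last two terms equals $-(B-g\eta-\frac12\bar U^2)$. We multiply by $\tr$, sum over the layers and add $\dot\Pi$. This gives
\begin{equation}\label{variation}
\dot\ell=\K\dot q-\B\dot\eta+\partial_x\sum_j\tr_j\int_{-d_j}^\eta\dot\psi_j\,\partial_x\psi_j\,\mathrm dz .
\end{equation}
In particular, $\partial_{s_1}\Phi=-\int_{\R^2}\eta\B$ and $\partial_{s_2}\Phi=\int_{\R^2}q\K$.

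\step{2} \emph{Conservation laws.} We apply \eqref{variation} to the variations $\partial_t$ and $\partial_x$, and use \eqref{main}. We find
\begin{align*}
\partial_t(q\K-\ell)+\partial_x\Big(q\B+\sum_j\tr_j\int_{-d_j}^\eta\partial_t\psi_j\,\partial_x\psi_j\,\mathrm dz\Big)&=0,\\
\partial_t(\eta\K)+\partial_x(\eta\B+\ell-2e)&=0 .
\end{align*}
All four densities are at least quadratic, so they belong to $W^{1,1}(\R^2)$. Thus $\int(q\K-\ell)\,\mathrm dx$ is both constant and integrable in $t$, and it must vanish. In the same way, $\int(\eta\B+\ell-2e)\,\mathrm dt=0$. This proves
\[
\partial_{s_2}\Phi=\Phi,\qquad \Phi-\partial_{s_1}\Phi=2E .
\]
Finally, $\hat q=c\hat\eta$ and $\hat\B=c\hat\K$ with $c$ real. Plancherel's identity gives $\int q\K=\int\eta\B$, that is, $\partial_{s_2}\Phi=-\partial_{s_1}\Phi$. These three relations imply \eqref{identities}.
\end{proof}

\begin{remark}\label{no shear}
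Suppose that $\sigma_j=0$, $U_1=U_2$ and $g(\rho_1-\rho_2)>0$. The proof above did not use $U_1\neq U_2$. In our frame $U_j=0$, so $\psi_j$ is linear in $q$. The identity $\partial_{s_2}\Phi=\Phi$ then says that the kinetic and potential energies, integrated in time, add up to zero. Hence there is no rogue wave.
\end{remark}

To use \eqref{identities}, we expand $\Phi$ and $E$. Let
\[
m=\sup_{\R^2}(|\eta|+|\partial_x\eta|),\qquad n=|\V|_{H^3(\R^2)},\qquad |\V|_{1/2}^2=\int_{\R^2}\jb\xi|\hat\V|^2,
\]
and note that $m\lesssim n$. The dispersive quadratic terms are
\[
\Phi^{\mathrm d}(s)=\frac12\sum_j\int_{\R^2}\mu_j(\xi)|s_2\hat q-s_1U_j\hat\eta|^2,\qquad E^{\mathrm d}=\frac14\sum_j\int_{\R^2}\xi\mu_j'(\xi)|\hat q-U_j\hat\eta|^2 .
\]
The hydrostatic density is
\[
\ell^{\mathrm h}(\eta,q)=\sum_j\frac{\tr_jf_j^2}{2(d_j+\eta)}+\Pi(\eta,q).
\]
It is a quadratic polynomial in $q$. By \eqref{frame},
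\begin{equation}\label{hydro}
\ell^{\mathrm h}(\eta,q)=\tfrac12\delta\eta^2+\tfrac12aq^2-\tfrac13\beta\eta^3+O\big(|\eta|^4+|\eta|^2|q|+|\eta||q|^2\big).
\end{equation}

\begin{lemma}\label{Lemma exp}
The following expansions hold at $s=(1,1)$. Those for $\Phi$ may be differentiated once in $s$.
\begin{itemize}
\item[1.] If $m$ is small, then
\[
\Phi(s)=\tfrac12\delta s_1^2|\eta|_2^2+\tfrac12as_2^2|q|_2^2+\Phi^{\mathrm d}(s)+O(m|\V|_{1/2}^2),\qquad E=E^{\mathrm d}+O(m|\V|^2_{1/2}).
\]
\item[2.] If $n$ is small, then
\[
\Phi(s)=\int_{\R^2}\ell^{\mathrm h}(s_1\eta,s_2q)+\Phi^{\mathrm d}(s)+O(n|\partial_x\V|_2^2),\qquad E=E^{\mathrm d}+O(n|\partial_x\V|_2^2).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We work in one layer at a fixed time, and integrate in $t$ at the end. We write $(\eta,q)$ for $(s_1\eta,s_2q)$. Let $H=d+\eta$ and $\phi(x,y)=\psi(x,-d+Hy)$. Then
\begin{equation}\label{flat}
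\int_{-d}^\eta|\nabla\psi|^2\,\mathrm dz=\int_0^1\Big(H\Big(\partial_x\phi-\frac{y\,\partial_x\eta}{H}\partial_y\phi\Big)^2+\frac{(\partial_y\phi)^2}{H}\Big)\,\mathrm dy .
\end{equation}
The first term on the right is the one that contributes to $e$. The function $\phi$ is the critical point of the $x$-integral of \eqref{flat}, with boundary values $0$ and $f$.

For a flat interface, $\hat\phi=\hat f\sinh(h\xi y)/\sinh(h\xi)$. In that case $\tr/2$ times the $x$-integral of \eqref{flat} equals $\frac12\int(\rho/h+\mu)|\hat f|^2$, and the first term contributes $\frac14\int\xi\mu'|\hat f|^2$.

\step{1} For complex $s$ with $|s_1|,|s_2|\le2$, the coefficients in \eqref{flat} are holomorphic in $s$ and differ from the flat ones by $O(m)$. Also,
\[
|f-(q-U\eta)|_{H^{1/2}(\R)}\lesssim m|\eta|_{H^{1/2}(\R)}.
\]
By the Lax--Milgram theorem, $\phi$ is holomorphic in $s$. In $H^1(\R\times(0,1))$, it differs from the flat solution with data $q-U\eta$ by $O(m|\V(t)|_{H^{1/2}})$. Inserting this in \eqref{flat} gives the first point, uniformly in $s$. Cauchy's estimates control the derivatives.

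\step{2} Write $\phi=yf+\tilde\phi$ with $\tilde\phi\in H^1_0$, and let $F=\partial_xf-f\partial_x\eta/H$. Since $\int_0^1\partial_y\tilde\phi\,\mathrm dy=0$, the right-hand side of \eqref{flat} equals
\[
\frac{f^2}{H}+\int_0^1\Big(H\Big(yF+\partial_x\tilde\phi-\frac{y\,\partial_x\eta}H\partial_y\tilde\phi\Big)^2+\frac{(\partial_y\tilde\phi)^2}H\Big)\,\mathrm dy .
\]
The term $f^2/H$ is the one that appears in $\ell^{\mathrm h}$. The function $\tilde\phi$ is the critical point in $H^1_0$ of the $x$-integral of the remaining term. The only source in this problem is $F$, and
\[
|F-\partial_x(q-U\eta)|\lesssim n|\partial_x\eta| .
\]
By the Lax--Milgram theorem, $\tilde\phi$ differs in $H^1$ by $O(n|\partial_x\V(t)|_{L^2})$ from the solution of the flat problem with source $\partial_x(q-U\eta)$. That flat problem produces $\Phi^{\mathrm d}$ and $E^{\mathrm d}$. We conclude as in Step 1.
\end{proof}

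\section{Proof of Theorem \ref{Thm2} and Corollary \ref{Cor}}\label{Sec Thm2}

\begin{proof}[Proof of Theorem \ref{Thm2}]
The first point is proved in Step 1, and the second in Steps 2 and 3.

\step{1} \emph{The lower bound.} Since $\delta$ is bounded on $\mathscr P$, we may assume that $m$ is small. Let
\[
A=\int_{\R^2}\frac{\xi^2}{\jb\xi}|\hat\V|^2,\qquad\text{so that}\quad |\V|_{1/2}^2\lesssim|\eta|_2^2+|q|_2^2+A .
\]
Both $\mu_j(\xi)$ and $\xi\mu_j'(\xi)$ are comparable to $\xi^2/\jb\xi$. By \eqref{shear}, $\Phi^{\mathrm d}(1,1)\sim E^{\mathrm d}\sim A$.

Suppose that $\delta>0$. By \eqref{identities} we have $(\partial_{s_1}+\partial_{s_2})\Phi=0$. The first point of Lemma \ref{Lemma exp} then gives
\begin{equation}\label{coercive}
|\delta|\,|\eta|_2^2+|q|_2^2+A\lesssim m|\V|_{1/2}^2 .
\end{equation}

Suppose that $\delta<0$. By \eqref{identities} we have $(2-\partial_{s_1}-\partial_{s_2})\Phi=2E$. The quadratic terms cancel on the left, so $A\lesssim m|\V|_{1/2}^2$. Next, the identity $(\partial_{s_2}-\partial_{s_1})\Phi=2E$ gives
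\[
a|q|_2^2-\delta|\eta|_2^2\lesssim A+m|\V|_{1/2}^2 .
\]
Thus \eqref{coercive} holds in this case too.

In both cases $|\delta|\,|\V|_{1/2}^2\lesssim m|\V|_{1/2}^2$. Since $\V\ne0$, we conclude that $|\delta|\lesssim m$.

\step{2} \emph{Small rogue waves are long waves.} Let $\xi_0\in(0,1)$ be a small number, to be fixed at the end, and assume that $n\le\xi_0^3$. The implicit constants below do not depend on $\xi_0$. By Step 1, $|\delta|\lesssim\xi_0^3$. For $|\xi|\ge\xi_0$, it follows from \eqref{D} and \eqref{shear} that
\[
\mathcal D(c,\xi)\gtrsim\xi_0^2\jb\xi(1+c^2).
\]
In this region, \eqref{Fourier} gives $|\hat\V|\lesssim\xi_0^{-2}\jb\xi^{-1}|\hat N|$. The trace theorem gives $\sup_t|\V(t)|_{H^{5/2}}\lesssim n$. Hence, by \eqref{dxN},
\[
\int_{|\xi|\ge\xi_0}\xi^2\jb\xi^5|\hat\V|^2\lesssim\xi_0^{-4}n^2\int_{\R^2}\xi^2\jb\xi^5|\hat\V|^2\le\xi_0^2\int_{\R^2}\xi^2\jb\xi^5|\hat\V|^2 .
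\]
For small $\xi_0$, the high frequency part of the right-hand side can be absorbed on the left. This yields
\[
\int_{|\xi|\ge\xi_0}\xi^2|\hat\V|^2\lesssim\xi_0^2|\partial_x\V|_2^2 .
\]
The low frequency part of $|\partial_xq|_2^2$ is at most $\xi_0^2|q|_2^2$. With $I=|\partial_x\eta|_2^2+|q|_2^2$, a second absorption gives
\begin{equation}\label{long}
|\partial_xq|_2^2+\int_{|\xi|\ge\xi_0}\xi^2|\hat\eta|^2\lesssim\xi_0^2I .
\end{equation}

\step{3} \emph{The sign of $\delta$.} The symbols $\mu_j$ and $\xi\mu_j'$ are $O(\xi^2)$ on $\R$. Near the origin,
\[
\mu_j=\tilde\mu_j(0)\xi^2+O(\xi^4),\qquad \xi\mu_j'=2\tilde\mu_j(0)\xi^2+O(\xi^4).
\]
Hence \eqref{long} implies
\[
\Phi^{\mathrm d}(s)=\tfrac12bs_1^2|\partial_x\eta|_2^2+O(\xi_0I),\qquad E^{\mathrm d}=\tfrac12b|\partial_x\eta|_2^2+O(\xi_0I).
\]
To bound the remainder in \eqref{hydro}, note that $\frac{\mathrm d}{\mathrm dt}\int\eta^2\,\mathrm dx=2\int q\,\partial_x\eta\,\mathrm dx$. Therefore
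\[
\int_{\R^2}\eta^4\le\Big(\sup_t\int\eta^2\,\mathrm dx\Big)\int\sup_x\eta^2\,\mathrm dt\le4|q|_2|\eta|_2|\partial_x\eta|_2^2\lesssim n^2I .
\]
It follows that $\int(\eta^4+\eta^2|q|+|\eta|q^2)\lesssim nI$. The second point of Lemma \ref{Lemma exp} now gives
\begin{align*}
\Phi(s)&=\frac{s_1^2}2\big(\delta|\eta|_2^2+b|\partial_x\eta|_2^2\big)+\frac{s_2^2}2\,a|q|_2^2-\frac{s_1^3}3\,\beta\int_{\R^2}\eta^3+O(\xi_0I),\\
E&=\frac b2|\partial_x\eta|_2^2+O(\xi_0I).
\end{align*}
The first expansion may again be differentiated in $s$, by Cauchy's estimates.

By \eqref{identities}, we have $6\Phi-2\partial_{s_1}\Phi-4\partial_{s_2}\Phi-4E=0$. The cubic term cancels in this combination, and we are left with
\[
\delta|\eta|_2^2=b|\partial_x\eta|_2^2+a|q|_2^2+O(\xi_0I).
\]
We fix $\xi_0$ so small that the right-hand side is at least $\frac12\min\{a,b\}\,I$. Since $\V\neq0$, we have $I>0$, and so $\delta>0$. The change of frame in Subsection \ref{Sec notation} alters $n$ only by a bounded factor, so the second point follows.
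\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
In the first case, \eqref{delta} and \eqref{beta} become
\[
\delta=\frac{(U_1-U_2)^2-U_c^2}{h_1/\rho_1+h_2/\rho_2},\qquad \beta=\frac32\gamma^2\Big(\frac1{\rho_1}-\frac1{\rho_2}\Big).
\]
Since $U_c>0$, we have $U_1\ne U_2$ and $\beta<0$ near the threshold. The claim follows from Theorems \ref{Thm1} and \ref{Thm2}.

In the second case we may take $\rho_1=\rho_2=1$. Then $\beta=(\sigma_1^2-\sigma_2^2)/8\ne0$. The quantity $\delta$ is a quadratic polynomial in $U_1-U_2$, with the simple roots
\[
\tfrac12(h_1\sigma_1+h_2\sigma_2)\pm\tfrac12\big((h_1+h_2)(h_1\sigma_1^2+h_2\sigma_2^2)\big)^{1/2}.
\]
Neither root vanishes, because the Cauchy--Schwarz inequality is strict when $\sigma_1\ne\sigma_2$. Theorem \ref{Thm1} therefore applies in an open interval next to each root.
\end{proof}

\appendix

\section{Tools}\label{Tools}

We collect here the properties of the spaces $\Y^r_\theta$ that were used above.

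\begin{lemma}\label{Lemma A1}
Let $r\ge0$ and $\theta\in[2,4]$.
\begin{itemize}
\item[1.] A bounded bilinear map $\mathsf H_1\times\mathsf H_2\to\mathsf H_3$, applied pointwise, is bounded from $\Y_2^r(\mathsf H_1)\times\Y_2^r(\mathsf H_2)$ to $\Y_4^r(\mathsf H_3)$.
\item[2.] If $0\le r'<r$, every derivative $\partial^\alpha$ is bounded from $\Y_\theta^r$ to $\Y_\theta^{r'}$.
\item[3.] If $r>0$, the embedding of $\Y_4^r(\mathbb C)$ in $\Y_3^0(\mathbb C)$ is compact.
\end{itemize}
\end{lemma}

\begin{proof}
For $r=0$, the first point is the product estimate in $H^2$ of a disc. The Leibniz formula extends it to $r>0$. The second point holds because $(1+l)^{|\alpha|}(r'/r)^l$ is bounded for $l\in\N$. For the third point, a bounded subset of $\Y_4^r$ is bounded in $H^3_{\mathrm{loc}}$. The discs with $|Y|\ge R$ contribute $O(1/R)$ to its norm in $\Y_3^0$. We conclude by Rellich's theorem.
\end{proof}

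\begin{lemma}\label{Lemma A2}
Let $r\ge0$ and $\theta\in[2,4]$.
\begin{itemize}
\item[1.] Let $M(\zeta):\mathsf H_1\to\mathsf H_2$ be an operator-valued symbol whose derivatives of order $0$ to $6$ are bounded by $C_0$. Then $M(\D):\Y_\theta^r(\mathsf H_1)\to\Y_\theta^r(\mathsf H_2)$ has norm $\lesssim C_0$.
\item[2.] For a scalar or matrix symbol, $M(\D):\Y_3^r\to\Y_2^r$ has norm $\lesssim[M]$.
\item[3.] For each $R\ge1$, the operator $\chi_R(\D)$ is bounded from $\Y_\theta^0$ to $\Y_\theta^r$.
\end{itemize}
\end{lemma}

\begin{proof}
All the spaces involved embed in $L^2$, so the multipliers are well defined. They commute with derivatives. For the first two points, it is therefore enough to estimate weighted suprema of local $L^2$ norms.

For the first point, multiplication by $M$ is bounded on $H^6$. Hence $M(\D)$ is bounded on $L^2(\jb{Y-Y'}^{12}\mathrm dY)$, uniformly in $Y'$. Write $v=\sum_{l\in\mathbb Z^2}v_l$, where $v_l$ is the restriction of $v$ to the unit square centered at $l$. Then
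\[
\|M(\D)v_l\|_{L^2(B(Y,1))}\lesssim C_0\jb{Y-l}^{-6}\|v_l\|_{L^2}.
\]
We conclude with the bound $\sum_l\jb{Y-l}^{-6}\jb l^{-\theta}\lesssim\jb Y^{-\theta}$.

For the second point, the symbol $(1-\chi)M$ is covered by the first point. We decompose $\chi M$ dyadically and integrate by parts three times in each piece. This bounds its kernel by
\[
C[M]\sum_{l\le1}2^{2l}\jb{2^lY}^{-3}\lesssim[M]\jb Y^{-2}.
\]
The claim follows because $\jb\cdot^{-2}*\jb\cdot^{-3}\lesssim\jb\cdot^{-2}$ on $\R^2$.

For the third point, we apply the first point to $\zeta^\alpha\chi_R(\zeta)$, for which $C_0\lesssim(1+|\alpha|)^6(2R)^{|\alpha|}$. These bounds are summable against $r^{|\alpha|}/\alpha!$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAT} N. Akhmediev, A. Ankiewicz and M. Taki, \emph{Waves that appear from nowhere and disappear without a trace}, Phys. Lett. A 373 (2009), 675--678.

\bibitem{BGMS} M. Berti, R. Grande, A. Maspero and G. Staffilani, \emph{Rogue waves and large deviations for 2D pure gravity deep water waves}, arXiv:2510.15159.

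\bibitem{CHA} A. Chabchoub, N. P. Hoffmann and N. Akhmediev, \emph{Rogue wave observation in a water wave tank}, Phys. Rev. Lett. 106 (2011), 204502.

\bibitem{CD} P. A. Clarkson and E. Dowie, \emph{Rational solutions of the Boussinesq equation and applications to rogue waves}, Trans. Math. Appl. 1 (2017), tnx003.

\bibitem{CS} W. Craig and C. Sulem, \emph{Numerical simulation of gravity waves}, J. Comput. Phys. 108 (1993), 73--83.

\bibitem{dBS} A. de Bouard and J.-C. Saut, \emph{Solitary waves of generalized Kadomtsev--Petviashvili equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997), 211--236.

\bibitem{DR} J. Duchon and R. Robert, \emph{Global vortex sheet solutions of Euler equations in the plane}, J. Differential Equations 73 (1988), 215--224.

\bibitem{EG} M. Ehrnstr\"om and M. D. Groves, \emph{A plethora of fully localised solitary waves for the full-dispersion Kadomtsev--Petviashvili equation}, arXiv:2512.15487.

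\bibitem{FP} G. Friesecke and R. L. Pego, \emph{Solitary waves on FPU lattices. I. Qualitative properties, renormalization and continuum limit}, Nonlinearity 12 (1999), 1601--1627.

\bibitem{GW} M. D. Groves and E. Wahl\'en, \emph{Fully localised three-dimensional solitary water waves on Beltrami flows with strong surface tension}, arXiv:2511.16843.

\bibitem{GLLWY} C. Gui, S. Lai, Y. Liu, J. Wei and W. Yang, \emph{From KP-I lump solution to travelling wave of 3D gravity capillary water wave problem}, arXiv:2509.06084.

\bibitem{HP} K. R. Helfrich and J. Pedlosky, \emph{Time-dependent isolated anomalies in zonal flows}, J. Fluid Mech. 251 (1993), 377--409.

\bibitem{Henninger} J. Henninger, \emph{Rogue waves for semilinear wave equations}, arXiv:2606.07021.

\bibitem{Hickernell} F. J. Hickernell, \emph{The evolution of large-horizontal-scale disturbances in marginally stable, inviscid, shear flows. I}, Stud. Appl. Math. 69 (1983), 1--21.

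\bibitem{KL} V. Kamotski and G. Lebeau, \emph{On 2D Rayleigh--Taylor instabilities}, Asymptot. Anal. 42 (2005), 1--27.

\bibitem{LannesTwo} D. Lannes, \emph{A stability criterion for two-fluid interfaces and applications}, Arch. Ration. Mech. Anal. 208 (2013), 481--567.

\bibitem{LannesBook} D. Lannes, \emph{The Water Waves Problem}, Math. Surveys Monogr. 188, Amer. Math. Soc., 2013.

\bibitem{LW} Y. Liu and J. Wei, \emph{Nondegeneracy, Morse index and orbital stability of the KP-I lump solution}, Arch. Ration. Mech. Anal. 234 (2019), 1335--1389; arXiv:1703.09879.

\bibitem{MZBIM} S. V. Manakov, V. E. Zakharov, L. A. Bordag, A. R. Its and V. B. Matveev, \emph{Two-dimensional solitons of the Kadomtsev--Petviashvili equation and their interaction}, Phys. Lett. A 63 (1977), 205--206.

\bibitem{Peregrine} D. H. Peregrine, \emph{Water waves, nonlinear Schr\"odinger equations and their solutions}, J. Austral. Math. Soc. Ser. B 25 (1983), 16--43.

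\bibitem{PR} M. Plum and W. Reichel, \emph{Breathers and rogue waves for semilinear curl-curl wave equations}, J. Elliptic Parabol. Equ. 9 (2023).

\bibitem{Su} Q. Su, \emph{Partial justification of the Peregrine soliton from the 2D full water waves}, Arch. Ration. Mech. Anal. 237 (2020); arXiv:1901.04083.

\bibitem{Wu} S. Wu, \emph{Mathematical analysis of vortex sheets}, Comm. Pure Appl. Math. 59 (2006), 1065--1206.

\end{thebibliography}

\end{document}
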